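\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\vbf}{\mathbf v}
\newcommand{\ebf}{\mathbf e}
\newcommand{\Rey}{\mathrm{Re}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inte}{int}

\title[Stokes flow past convex bodies]{Positivity of the biharmonic Green function on unions of balls and absence of separation in Stokes flow past convex bodies of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
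\noindent
We prove that uniform axial Stokes flow never separates from a convex body of revolution.
The vorticity has one sign, the velocity vanishes nowhere in the fluid, and every streamline off the axis runs from upstream to downstream infinity.
Edges, tips and flat faces are allowed. In particular, the separation that Michael and O'Neill suggested in 1977 for thin asymmetric biconvex lenses does not occur.
We also obtain sharp upper and lower bounds on the wall vorticity.
These results follow from an extension of Boggio's theorem, valid in every dimension: the Green function of the clamped plate is positive whenever the domain is a union of balls containing the pole.
The proof is not perturbative. It identifies the boundary values of the Laplacian with a fixed point of a positive operator that preserves harmonic measure.
\medskip

\noindent
\textbf{AMS subject classification}: 31B30, 35B50, 35J40, 76D07.
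\medskip

\noindent
\textbf{Keywords}: Stokes flow; separation; convex bodies; biharmonic Green function; Boggio--Hadamard problem; maximum principles.
\end{abstract}

\maketitle

%-----------------------------------------------------------
\section{Introduction}
%-----------------------------------------------------------

A viscous flow can separate from a wall and form eddies even when inertia is absent.
This happens in corners~\cite{Moffatt}, in the hollow of a spherical cap~\cite{DOR}, and between two nearby spheres~\cite{DODR}; see~\cite{Taneda} for experiments and~\cite{HasimotoSano} for a survey.
In each of these examples the obstacle is not convex. This raises a basic question: can a uniform Stokes flow separate from a convex body?

For bodies of revolution in an axial stream, the available evidence comes from particular shapes and from local expansions.
The classical flows past spheres and spheroids do not separate.
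Payne and Pell~\cite{PaynePell} solved the problem for lenses, and Wakiya~\cite{Wakiya} studied the flow near a vertex.
Michael and O'Neill~\cite{MichaelONeill} investigated how the geometry of the wall influences separation.
They found separation on the concave face of a thin concave--convex lens, and none near the rim of a symmetric biconvex lens.
Their analysis also suggested that the flow separates very near the rim on the flatter face of a thin \emph{asymmetric biconvex} lens, which is a convex body.
To the best of our knowledge, the question for general convex bodies of revolution has remained undecided.

The obstruction is that the stream function solves a fourth-order equation, for which there is no general maximum principle.
The same obstruction underlies the Boggio--Hadamard problem of deciding when the Green function of the clamped plate is positive; see~\cite{GGS}.
Boggio~\cite{Boggio} proved positivity on balls by means of an explicit formula.
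Positivity fails on long rectangles~\cite{Duffin49} and on eccentric ellipses~\cite{Garabedian}.
It is known for small smooth perturbations of a ball~\cite{GS96,GR10} and for certain planar domains with explicit Green functions, such as a range of lima\c cons~\cite{DS}.
On general domains it is known near the pole~\cite{Nehari,GS07}.

In this paper we give a geometric criterion for positivity that requires neither smoothness nor closeness to a ball.
If a bounded domain in $\R^d$, $d\ge2$, is a union of balls containing the pole, then its Green function is positive.
Moreover, this function lies between the Green functions of inscribed and circumscribed balls containing the pole; see Theorem~\ref{thm:green}.
Inversion in the pole maps these domains onto the exteriors of convex bodies, and axisymmetric Stokes flow corresponds to $d=5$.
We deduce in Theorem~\ref{thm:stokes} that axial Stokes flow past any convex body of revolution is free of separation, eddies and interior stagnation points.
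We also treat symmetric plane flows and, for smooth bodies, the wall vorticity at small positive Reynolds number.

The proof associates with the biharmonic function $u$ the harmonic functions $\ell\Delta u-2\nabla\ell\cdot\nabla u$, where $\ell$ is affine.
Such combinations are classical, and occur in Almansi's decomposition~\cite{Almansi} and in Duffin's reflection formula~\cite{Duffin55}.
We let $\ell$ run through the supporting hyperplanes of the body. This shows that the boundary values of $\Delta u$ are fixed by a positive operator.
Convexity thus plays a role similar to the one it has in C.~Neumann's treatment of the double layer potential~\cite{Neumann}.
The operator turns out to preserve the harmonic measure at infinity, and an argument of Perron--Frobenius type then forces its fixed points to have one sign.
The passage to five dimensions is taken from Weinstein's axially symmetric potential theory~\cite{Weinstein}, which was applied to Stokes flow in~\cite{PaynePell}.

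Our criterion concerns a given pole, and does not assert positivity for all poles in the domain.
The application to fluids requires the body to be symmetric about the direction of the stream; oblique incidence is not covered.

\paragraph*{\textbf{Outline of the paper.}}
Section~\ref{sec:setting} defines the Green function, the potential of a convex body and the Stokes flow, and relates them to each other.
Section~\ref{sec:technical} constructs the harmonic functions and the boundary operator.
Positivity and comparison are proven in Section~\ref{sec:positivity}, and are applied to viscous flows in Section~\ref{sec:flows}.
Section~\ref{sec:conclusions} lists the questions that remain.

\paragraph*{\textbf{Notation.}}
Throughout, $d\ge2$ and ``smooth'' means $\mathcal C^\infty$.
A convex body is a compact convex set $K\subset\R^d$ with nonempty interior $\inte K$.
Its exterior $E:=\R^d\setminus K$ is connected, and $\nu$ is the unit normal on $\partial K$ pointing into $E$.
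A boundary point is called smooth if the boundary is a smooth hypersurface near that point.
We write $Jx:=x/|x|^2$ for the inversion and $D^k$ for the derivatives of order~$k$.
Functions in $H^2_0$ are extended by zero.

%-----------------------------------------------------------
\section{The Green function, the exterior potential and the Stokes flow}\label{sec:setting}
%-----------------------------------------------------------

\subsection{The clamped Green function}
The fundamental solution of $\Delta^2$ is
\[
\Gamma(x):=
\begin{cases}
(8\pi)^{-1}|x|^2\log|x| & \text{if } d=2,\\
-(8\pi^2)^{-1}\log|x| & \text{if } d=4,\\
c_d\,|x|^{4-d} & \text{otherwise},
\end{cases}
\qquad c_d:=\frac{1}{2(d-2)(d-4)|\mathbb S^{d-1}|}.
\]
In every dimension, $\Delta\Gamma(x)\to-\infty$ and $|\Gamma|+|\nabla\Gamma|=o(|\Delta\Gamma|)$ as $x\to0$.

Let $\Omega\subset\R^d$ be a bounded open set. We always place the pole at $0\in\Omega$.
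Pick $\chi\in\mathcal C_c^\infty(\Omega)$ equal to $1$ near $0$, so that $\Delta^2(\chi\Gamma)=\delta_0+f$ with $f\in\mathcal C_c^\infty(\Omega)$.
The Green function is $G_\Omega:=\chi\Gamma-w_\Omega$, where $w_\Omega\in H^2_0(\Omega)$ solves
\begin{equation}\label{eq:corrector}
\int_\Omega\Delta w_\Omega\,\Delta\varphi=\int_\Omega f\varphi\qquad\forall\varphi\in H^2_0(\Omega).
\end{equation}
We use the following standard facts; see e.g.~\cite{GGS}.
The function $G_\Omega$ does not depend on $\chi$, and $G_\Omega-\Gamma$ is smooth and biharmonic in $\Omega$.
Near smooth boundary points, $G_\Omega$ is smooth up to the boundary, where it vanishes with its gradient.
If $d\le3$, then $G_\Omega\in H^2_0(\Omega)$ and $G_\Omega(0)=\int_\Omega|\Delta G_\Omega|^2>0$.

\begin{lem}[Approximation from within]\label{lem:approx}
Let $\Omega_j\subset\Omega$ be open sets such that each compact subset of $\Omega$ lies in $\Omega_j$ for all large $j$.
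Then $G_{\Omega_j}-G_\Omega\to0$ locally uniformly in $\Omega$, together with all derivatives.
\end{lem}
\begin{proof}
For large $j$ we may use the same $\chi$ for $\Omega_j$ and $\Omega$.
By~\eqref{eq:corrector}, $w_{\Omega_j}$ is the orthogonal projection of $w_\Omega$ onto $H^2_0(\Omega_j)$.
The density of $\mathcal C_c^\infty(\Omega)$ gives $w_{\Omega_j}\to w_\Omega$ in $H^2_0(\Omega)$.
The difference is biharmonic in $\Omega_j$, so interior estimates give the assertion.
\end{proof}

\subsection{Flowers and the potential of a convex body}
We borrow the following name, and the connection with inversion, from~\cite{MMR}.

\begin{definition}[Flower]
A flower is a bounded open set which is the union of a nonempty family of open balls, each containing the origin.
\end{definition}

\begin{lem}[Inversion of flowers]\label{lem:flower}
The flowers are exactly the sets $\Omega=J(E)\cup\{0\}$, where $E$ is the exterior of a convex body $K$ with $0\in\inte K$.
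\end{lem}
\begin{proof}
The open balls containing $0$ are the sets $\{|x|^2-2a\cdot x<b\}$ with $a\in\R^d$ and $b>0$.
The point $Jx$ lies in such a ball if and only if $x$ lies outside $\{b|x|^2+2a\cdot x\le1\}$.
The latter sets are exactly the closed balls with $0$ in their interior.
Unions of balls of the first kind therefore correspond to intersections of balls of the second kind, and the union is bounded if and only if $0$ is interior to the intersection.
Finally, an intersection of closed balls is compact and convex, and every convex body is the intersection of the closed balls containing it.
\end{proof}

Given such a body $K$, there are smooth, strictly convex bodies $K_j$ with
\begin{equation}\label{eq:Kj}
K\subset\inte K_j,\qquad K_j\subset(1+1/j)K.
\end{equation}
For instance, mollify the gauge function of $K$, add a small multiple of $|x|^2$, and take a sublevel set.
The corresponding flowers $\Omega_j$ are smooth, have closure in $\Omega$, and satisfy the hypothesis of Lemma~\ref{lem:approx}.

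We define the \emph{potential} of $K$ as the Kelvin transform of the Green function:
\begin{equation}\label{eq:potential}
u(x)=u_K(x):=\gamma_d\,|x|^{4-d}G_\Omega(Jx)\quad\text{in }E,\qquad u:=0\quad\text{on }K.
\end{equation}
Here $\gamma_2=\gamma_3=1$, $\gamma_4=8\pi^2$, and $\gamma_d=1/c_d>0$ for $d\ge5$.
The Kelvin transform preserves biharmonicity~\cite{GGS}, so $\Delta^2u=0$ in $E$.
Moreover, $\eta u\in H^2_0(E)$ for every $\eta\in\mathcal C_c^\infty(\R^d)$, and in particular $u\in H^2_{\mathrm{loc}}(\R^d)$.
Near a smooth point $\xi\in\partial K$, both $u$ and $\nabla u$ vanish on $\partial K$. Since $J$ is conformal with factor $|x|^{-2}$, it follows that
\begin{equation}\label{eq:boundary-laplacian}
\Delta u(\xi)=\gamma_d\,|\xi|^{-d}\,(\Delta G_\Omega)(J\xi).
\end{equation}

\begin{lem}[Behaviour at infinity]\label{lem:infinity}
There is $a\in\R$, with $a>0$ if $d\le3$, such that
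\begin{equation}\label{eq:expansion}
u=A+a|x|^{4-d}+b,\qquad D^kb=O(|x|^{3-d-k})\quad\text{as }|x|\to\infty,\quad k\ge0.
\end{equation}
Here $A=-(8\pi)^{-1}\log|x|$ if $d=2$, $A=-(8\pi)^{-1}$ if $d=3$, $A=\log|x|$ if $d=4$, and $A=1$ if $d\ge5$.
In particular, $u(x)>0$ for large $|x|$.

If $d\ge5$, then $u$ is the only biharmonic function in $E$ such that $\eta u\in H^2_0(E)$ for all $\eta\in\mathcal C_c^\infty(\R^d)$ and $D^k(u-1)=O(|x|^{4-d-k})$ for $k\le2$.
Hence, it does not depend on the choice of the origin in $\inte K$.
\end{lem}
\begin{proof}
Write $G_\Omega=\Gamma+S$, with $S$ smooth near $0$.
The three terms in~\eqref{eq:expansion} are the transforms~\eqref{eq:potential} of $\Gamma$, $S(0)$ and $S-S(0)$.
If $d\le3$, then $a=S(0)=G_\Omega(0)>0$.

Let $d\ge5$, and let $w$ be the difference of two functions with the stated properties.
Take a cutoff $\eta\ge0$ equal to $1$ near $0$, and set $\eta_t:=\eta(\cdot/t)$. As $t\to\infty$,
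\[
0=\int_E\Delta w\,\Delta(\eta_tw)=\int_E\eta_t|\Delta w|^2+O(t^{4-d}).
\]
Thus the zero extension of $w$ is harmonic in $\R^d$. It tends to zero at infinity, so it vanishes.
\end{proof}

For example, if $d=5$ and $K$ is the ball with centre $c$ and radius $R$, then
\begin{equation}\label{eq:ball}
u_K=1-\frac{3R}{2|x-c|}+\frac{R^3}{2|x-c|^3},\qquad\Delta u_K=\frac{3R}{|x-c|^3}.
\end{equation}

\subsection{The Stokes problem}
Write the points of $\R^3$ as $(z,y)\in\R\times\R^2$, and let $r=|y|$ and $\theta$ be the polar coordinates of $y$.
Let $\Bcal\subset\R^3$ be a convex body which is invariant under rotations about the $z$-axis. We may assume that $0\in\inte\Bcal$.
The Stokes problem reads: find $(\vbf,p)$ such that
\begin{equation}\label{eq:stokes}
\begin{cases}
-\Delta\vbf+\nabla p=0,\quad\nabla\cdot\vbf=0 & \text{in }\R^3\setminus\Bcal,\\
\vbf=0 & \text{on }\partial\Bcal,\\
\vbf\to\ebf_z & \text{at infinity}.
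\end{cases}
\end{equation}
On an exterior Lipschitz domain, this problem has exactly one weak solution with $\nabla\vbf\in L^2$ and $\vbf-\ebf_z\in L^6$; see~\cite[Chapter~V]{Galdi}.
Its stream function $\psi$, which vanishes on the axis, and its vorticity $\omega$ are defined by
\[
v_z=r^{-1}\partial_r\psi,\qquad v_r=-r^{-1}\partial_z\psi,\qquad\curl\vbf=\omega\,\ebf_\theta.
\]
On the wall, $\omega$ is the shear stress up to orientation.
Separation means that $\omega$ changes sign along the wall, or that a streamline $\psi=0$ leaves the body away from the axis.

We lift the body to five dimensions by setting
\begin{equation}\label{eq:lift}
K:=\{(z,Y)\in\R\times\R^4:(z,|Y|,0)\in\Bcal\}.
\end{equation}
The convexity and symmetry of $\Bcal$ imply that
\begin{equation}\label{eq:solid}
(z,Y)\in K\ \text{ and }\ |Y'|\le|Y|\quad\Longrightarrow\quad(z,Y')\in K.
\end{equation}
Together with the triangle inequality, this shows that $K$ is a convex body.
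Its potential is invariant under orthogonal maps of $Y$, and we regard it as a function of $z$ and $r=|Y|$.
On such functions the Laplacian of $\R^5$ is $\partial_z^2+\partial_r^2+3r^{-1}\partial_r$.

\begin{prop}[Five-dimensional representation]\label{prop:lift}
Let $u$ be the potential of the body~\eqref{eq:lift}. The solution of~\eqref{eq:stokes} satisfies
\begin{equation}\label{eq:representation}
\psi=\tfrac12r^2u,\qquad v_z=u+\tfrac12r\,\partial_ru,\qquad v_r=-\tfrac12r\,\partial_zu,\qquad\omega=-\tfrac12r\,\Delta u,
\end{equation}
where $\Delta u$ is the Laplacian in $\R^5$.
\end{prop}
\begin{proof}
For an invariant function $\varphi$ on $\R^5$, restrict $\varphi$ to $Y=(y,0,0)$ and set
\[
\vbf[\varphi]:=\big(\varphi+\tfrac12y\cdot\nabla_y\varphi,\ -\tfrac12y\,\partial_z\varphi\big).
\]
We verify that $\vbf[u]$ solves~\eqref{eq:stokes}. It is smooth in the fluid, and differentiation gives
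\[
\nabla\cdot\vbf[u]=0,\qquad\curl\vbf[u]=-\tfrac12r(\Delta u)\,\ebf_\theta,\qquad\Delta\curl\vbf[u]=-\tfrac12r(\Delta^2u)\,\ebf_\theta=0.
\]
The fluid domain is simply connected, so $\Delta\vbf[u]$ is a gradient.
By~\eqref{eq:expansion}, $\vbf[u]-\ebf_z=O(|x|^{-1})$ and $\nabla\vbf[u]=O(|x|^{-2})$ at infinity.

It remains to consider the wall. If $\varphi$ is smooth, invariant and compactly supported, then $|\nabla\vbf[\varphi]|\le C(r|D^2\varphi|+|\nabla\varphi|)$. Hardy's inequality in $\R^4$ yields
\begin{equation}\label{eq:hardy}
\int_{\R^3}|\nabla\vbf[\varphi]|^2\le C\int_{\R^5}\Big(|D^2\varphi|^2+\frac{|\nabla\varphi|^2}{|Y|^2}\Big)\le C\int_{\R^5}|D^2\varphi|^2.
\end{equation}
Let $\eta$ be an invariant cutoff equal to $1$ near $K$.
By averaging over rotations, $\eta u$ is a limit in $H^2$ of invariant functions in $\mathcal C_c^\infty(E)$.
Hence~\eqref{eq:hardy} shows that $\vbf[u]$ is of class $H^1$ near $\Bcal$, with zero trace.
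The assertion follows from uniqueness.
\end{proof}

%-----------------------------------------------------------
\section{Harmonic companions and a positive boundary operator}\label{sec:technical}
%-----------------------------------------------------------

This section collects the second-order tools used in Section~\ref{sec:positivity}.
Given $\ell(x)=\alpha+\beta\cdot x+\kappa|x|^2$, with $\alpha,\kappa\in\R$ and $\beta\in\R^d$, define
\begin{equation}\label{eq:companion}
M_\ell w:=\ell\,\Delta w-2\nabla\ell\cdot\nabla w+2\kappa(4-d)\,w.
\end{equation}

\begin{lem}[Harmonic companions]\label{lem:companion}
Every smooth function $w$ satisfies $\Delta(M_\ell w)=\ell\,\Delta^2w$.
If $w$ is smooth up to a hypersurface with unit normal $\nu$, and $w$ and $\nabla w$ vanish on it, then on that hypersurface
\begin{equation}\label{eq:cauchy}
M_\ell w=\ell\,\Delta w,\qquad\partial_\nu(M_\ell w)=\ell\,\partial_\nu\Delta w-(\partial_\nu\ell)\,\Delta w.
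\end{equation}
\end{lem}
\begin{proof}
The first assertion follows from
\[
\Delta(\ell\Delta w)=\ell\Delta^2w+2\nabla\ell\cdot\nabla\Delta w+2d\kappa\Delta w,
\qquad
\Delta(\nabla\ell\cdot\nabla w)=\nabla\ell\cdot\nabla\Delta w+4\kappa\Delta w.
\]
On the hypersurface, the tangential derivatives of $\nabla w$ vanish, so $D^2w=(\Delta w)\,\nu\otimes\nu$.
Therefore $\partial_\nu(\nabla\ell\cdot\nabla w)=(\partial_\nu\ell)\Delta w$, which gives~\eqref{eq:cauchy}.
\end{proof}

We call a harmonic function in $E$ \emph{regular} if it is $O(|x|^{2-d})$ at infinity.

\begin{lem}[Regularity at infinity]\label{lem:regular}
If $u$ is the potential of a convex body and $\ell$ is affine, then $M_\ell u$ is a regular harmonic function in $E$.
\end{lem}
\begin{proof}
Harmonicity follows from Lemma~\ref{lem:companion}.
For the decay, we apply $M_1=\Delta$ and $M_{x_i}=x_i\Delta-2\partial_i$ to each term of~\eqref{eq:expansion}.
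We have $\Delta A=2|x|^{-2}$ if $d=4$, and $\Delta A=0$ otherwise.
Further, $M_{x_i}A=0$ if $d\ge3$, and $M_{x_i}A=O(|x|^{-1})$ if $d=2$.
Next, $\Delta|x|^{4-d}=2(4-d)|x|^{2-d}$ and $M_{x_i}|x|^{4-d}=0$.
Finally, $M_\ell b=O(|x|^{2-d})$.
\end{proof}

We now take $K$ smooth and strictly convex, and recall some facts on the exterior Dirichlet problem.
The Kelvin transform $h\mapsto|x|^{2-d}h(Jx)$ reduces them to the corresponding facts on the bounded domain $\Omega$.
Each $f\in\mathcal C^\infty(\partial K)$ has a unique regular harmonic extension $\Hcal f$, which is smooth up to $\partial K$.
If $f\ge0$ and $f\not\equiv0$, then $\Hcal f>0$ in $E$.
The Dirichlet-to-Neumann map $Nf:=\partial_\nu\Hcal f$ is symmetric:
\begin{equation}\label{eq:symmetry}
\int_{\partial K}f_1\,Nf_2=\int_{\partial K}f_2\,Nf_1.
\end{equation}
Let $g$ be the Green function of the Laplacian in $E$ with pole at infinity.
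It is positive and harmonic in $E$, and vanishes on $\partial K$.
It is normalised so that $g-1$ is regular if $d\ge3$, and $g-\log|x|$ is regular if $d=2$.
By Hopf's lemma,
\[
P:=\partial_\nu g>0\qquad\text{on }\partial K.
\]
Up to a constant factor, $P$ is the density of the harmonic measure at infinity.

For $\xi\in\partial K$, the affine function $\ell_\xi(x):=\nu(\xi)\cdot(\xi-x)$ vanishes at $\xi$ and is positive on $K\setminus\{\xi\}$.
We define the linear operator $T$ on $\mathcal C^\infty(\partial K)$ by
\begin{equation}\label{eq:T}
Tf(\xi):=N(\ell_\xi f)(\xi)=\big(\nu(\xi)\cdot\xi\big)Nf(\xi)-\sum_{i=1}^d\nu_i(\xi)\,N(x_if)(\xi).
\end{equation}

\begin{prop}[Positivity and invariance]\label{prop:T}
Let $K$ be smooth and strictly convex, and let $f\in\mathcal C^\infty(\partial K)$ with $f\not\equiv0$.
\begin{enumerate}[(i)]
\item If $f\ge0$, then $Tf>0$ on $\partial K$.
\item We have $\int_{\partial K}P\,Tf=\int_{\partial K}Pf$.
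\item If $Tf=f$, then either $f>0$ on $\partial K$ or $f<0$ on $\partial K$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The function $\ell_\xi f$ is nonnegative, is not identically zero, and vanishes at $\xi$.
Hence $\Hcal(\ell_\xi f)$ is positive in $E$ and vanishes at $\xi$, and Hopf's lemma gives $Tf(\xi)>0$.

(ii) The functions $\partial_ig$ and $x\cdot\nabla g$ are harmonic and regular, also when $d=2$.
Since $\nabla g=P\nu$ on $\partial K$, their boundary values are $P\nu_i$ and $P\,\nu\cdot x$.
Using~\eqref{eq:T} and~\eqref{eq:symmetry}, we find that
\begin{align*}
\int_{\partial K}P\,Tf
&=\int_{\partial K}(x\cdot\nabla g)\,Nf-\sum_{i=1}^d\int_{\partial K}\partial_ig\;N(x_if)\\
&=\int_{\partial K}f\Big(\partial_\nu(x\cdot\nabla g)-\sum_{i=1}^dx_i\,\partial_\nu\partial_ig\Big)
=\int_{\partial K}f\,\partial_\nu g.
\end{align*}

(iii) Suppose that $f$ takes both signs.
Choose smooth functions $\varphi_\pm\not\equiv0$ with $0\le\varphi_\pm\le\max(\pm f,0)$.
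By (i), there is $m>0$ such that $T\varphi_\pm\ge m$ on $\partial K$.
The smooth function $F:=(f^2+m^2)^{1/2}$ satisfies $F\pm f\ge2\varphi_\pm$.
Applying $T$ gives $TF\pm f\ge2m$. Consequently,
\[
TF\ge|f|+2m\ge F+m.
\]
Integration against $P$ contradicts (ii).
Thus $f$ does not change sign, and (i) shows that $f=Tf$ has no zeros.
\end{proof}

The last tool is a maximum principle for $M_\ell$ when $\ell$ defines a ball.

\begin{lem}[Maximum principle in a ball]\label{lem:mp}
Let $\ell(x)=|x-c|^2-R^2$, and let $U$ be an open subset of the ball $B=\{\ell<0\}$.
If $w\in\mathcal C^2(U)\cap\mathcal C^0(\overline U)$ satisfies $M_\ell w\ge0$ in $U$ and $w\ge0$ on $\partial U$, then $w\ge0$ in $U$.
\end{lem}
\begin{proof}
From~\eqref{eq:companion} we obtain $M_\ell\ell=8\ell-8|x-c|^2=-8R^2$.
For small $\varepsilon>0$, the function $q:=\varepsilon-\ell$ is therefore positive on $\overline B$ and satisfies $M_\ell q=8R^2+2(4-d)\varepsilon>0$.

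If $w$ is negative somewhere, then $t:=\max_{\overline U}(-w/q)$ is positive and is attained at some $x_0\in U$.
The function $w+tq$ is nonnegative and vanishes at $x_0$. Hence
\[
M_\ell(w+tq)(x_0)=\ell(x_0)\,\Delta(w+tq)(x_0)\le0,
\]
which contradicts $M_\ell w+tM_\ell q>0$.
\end{proof}

%-----------------------------------------------------------
\section{Positivity and comparison}\label{sec:positivity}
%-----------------------------------------------------------

We first determine the sign structure of the potential, and then return to the Green function.

\subsection{The potential of a convex body}
Wherever $\Delta u\ne0$, set
\[
\Phi(x):=x-\frac{2\nabla u(x)}{\Delta u(x)}.
\]
For every affine $\ell$, definition~\eqref{eq:companion} then reads
\begin{equation}\label{eq:Phi}
M_\ell u(x)=\Delta u(x)\;\ell\big(\Phi(x)\big).
\end{equation}

\begin{thm}[Positivity of the potential]\label{thm:potential}
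Let $K\subset\R^d$, $d\ge2$, be a convex body with $0\in\inte K$, and let $u$ be its potential.
\begin{enumerate}[(i)]
\item For every $x\in E$, we have $\Delta u(x)>0$ and $\Phi(x)\in\inte K$.
\item In $E$, we have $u>0$ and $\nabla u\ne0$. If $d\ge5$, then also $u<1$.
\item At every smooth point $\xi\in\partial K$, we have $\Delta u(\xi)>0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\mathcal A$ be the set of affine functions $\ell\not\equiv0$ which are nonnegative on $K$.
A point belongs to $\inte K$ if and only if every $\ell\in\mathcal A$ is positive there.
Since $1\in\mathcal A$, identity~\eqref{eq:Phi} shows that (i) is equivalent to
\begin{equation}\label{eq:claim}
M_\ell u>0\quad\text{in }E\qquad\forall\ell\in\mathcal A.
\end{equation}

\paragraph*{\textbf{Smooth, strictly convex bodies.}}
Let $\lambda$ be the restriction of $\Delta u$ to $\partial K$.
Lemma~\ref{lem:regular} and the first identity in~\eqref{eq:cauchy} give
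\begin{equation}\label{eq:extension}
M_\ell u=\Hcal(\ell\lambda)\qquad\text{for every affine }\ell.
\end{equation}
Take $\ell=\ell_\xi$, for which $\ell_\xi(\xi)=0$ and $\partial_\nu\ell_\xi(\xi)=-1$.
The second identity in~\eqref{eq:cauchy} yields
\[
T\lambda(\xi)=\partial_\nu(M_{\ell_\xi}u)(\xi)=\lambda(\xi)\qquad\forall\xi\in\partial K.
\]
If $\lambda\equiv0$, then~\eqref{eq:extension} gives $\Delta u=0$ and $M_{x_i}u=0$.
This implies $\nabla u=0$ and hence $u\equiv0$, contrary to Lemma~\ref{lem:infinity}.
Proposition~\ref{prop:T}(iii) therefore provides $s\in\{1,-1\}$ such that $s\lambda>0$ on $\partial K$.

By~\eqref{eq:extension}, we have $sM_\ell u>0$ in $E$ for all $\ell\in\mathcal A$.
In particular $s\Delta u>0$, and~\eqref{eq:Phi} shows that $\Phi(x)\in\inte K$ for either value of $s$.
Thus $\Phi(x)\ne x$, which means that $u$ has no critical points in $E$.

The function $u$ vanishes on $\partial K$ and is positive for large $|x|$.
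If it were nonpositive at a point of $E$, it would attain its minimum over $\overline E$ at a point of $E$, and this would be a critical point.
Hence $u>0$ in $E$.
It follows that $\lambda=\partial_\nu^2u\ge0$, so $s=1$ and~\eqref{eq:claim} holds.
If $d\ge5$, then $u$ is subharmonic and tends to $1$ at infinity, so $u\le1$.

\paragraph*{\textbf{General convex bodies.}}
Let $K_j$ be as in~\eqref{eq:Kj}.
By Lemma~\ref{lem:approx}, their potentials converge to $u$ locally uniformly in $E$, with all derivatives.
Hence $u\ge0$, and $u\le1$ if $d\ge5$.
Given $\ell\in\mathcal A$ and $\varepsilon>0$, the function $\ell+\varepsilon$ is positive on $K_j$ for large $j$.
Letting $j\to\infty$ and then $\varepsilon\to0$, we obtain $M_\ell u\ge0$ in $E$.

As $M_\ell u$ is harmonic, it is either positive or identically zero.
In the second case, $u\in H^2_{\mathrm{loc}}(\R^d)$ satisfies
\[
\ell\,\Delta u-2\nabla\ell\cdot\nabla u=0\qquad\text{almost everywhere in }\R^d,
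\]
because $u$ vanishes on $K$ and $\partial K$ is a null set.
This equation is elliptic with analytic coefficients on the connected, unbounded open set $\{\ell>0\}$, so $u$ is analytic there.
That set contains $\inte K$, and hence $u$ vanishes on all of it.
This contradicts Lemma~\ref{lem:infinity} and proves~\eqref{eq:claim}.

As before, (i) excludes critical points in $E$.
In particular, $u$ attains neither its lower bound $0$ nor, for $d\ge5$, its upper bound $1$. This proves (ii).

\paragraph*{\textbf{Smooth boundary points.}}
If $\xi\in\partial K$ is smooth, then $\ell_\xi\in\mathcal A$.
The harmonic function $M_{\ell_\xi}u$ is positive in $E$, is smooth up to the boundary near $\xi$, and vanishes at $\xi$.
Hopf's lemma and~\eqref{eq:cauchy} give $\Delta u(\xi)=\partial_\nu(M_{\ell_\xi}u)(\xi)>0$.
\end{proof}

\begin{remark}[The map $\Phi$]
For the ball~\eqref{eq:ball}, one finds $\Phi(x)=c+R^2(x-c)/|x-c|^2$.
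Thus $\Phi$ extends the inversion in a sphere to arbitrary convex bodies.
\end{remark}

\subsection{The Green function of a flower}

\begin{thm}[Boggio's theorem for unions of balls]\label{thm:green}
Let $d\ge2$.
\begin{enumerate}[(i)]
\item If $\Omega\subset\R^d$ is a flower, then $G_\Omega>0$ in $\Omega\setminus\{0\}$, and $\Delta G_\Omega>0$ at every smooth point of $\partial\Omega$.
\item If $\Omega_1$ and $\Omega_2$ are flowers and $\Omega_1\subset B\subset\Omega_2$ for some open ball $B$, then
\[
G_{\Omega_1}\le G_{\Omega_2}\qquad\text{in }\Omega_1\setminus\{0\}.
\]
\end{enumerate}
\end{thm}
\begin{proof}
Assertion (i) follows from Lemma~\ref{lem:flower} and Theorem~\ref{thm:potential}, by~\eqref{eq:potential} and~\eqref{eq:boundary-laplacian}.

For (ii), suppose first that both flowers are smooth, and write $B=\{\ell<0\}$ with $\ell(x)=|x-c|^2-R^2$.
We have $\ell\le0$ on $\partial\Omega_1$ and $\ell\ge0$ on $\partial\Omega_2$.
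Hence (i) and~\eqref{eq:cauchy} imply that
\begin{equation}\label{eq:signs}
M_\ell G_{\Omega_1}\le0\quad\text{on }\partial\Omega_1,\qquad M_\ell G_{\Omega_2}\ge0\quad\text{on }\partial\Omega_2.
\end{equation}
The function $M_\ell G_{\Omega_2}$ is harmonic in $\Omega_2\setminus\{0\}$.
Near the origin it equals $(\ell(0)+o(1))\Delta\Gamma$, which tends to $+\infty$ because $\ell(0)<0$.
By the maximum principle,
\begin{equation}\label{eq:outer}
M_\ell G_{\Omega_2}\ge0\qquad\text{in }\overline{\Omega_2}\setminus\{0\}.
\end{equation}
The difference $w:=G_{\Omega_2}-G_{\Omega_1}$ is smooth on $\overline{\Omega_1}$ and biharmonic in $\Omega_1$, so $M_\ell w$ is harmonic in $\Omega_1$.
By~\eqref{eq:signs} and~\eqref{eq:outer}, $M_\ell w$ is nonnegative on $\partial\Omega_1$, and hence in $\Omega_1$.
Moreover, $w=G_{\Omega_2}\ge0$ on $\partial\Omega_1$.
Lemma~\ref{lem:mp} gives $w\ge0$.

In general, let $\Omega_{1,i}$ and $\Omega_{2,j}$ be the smooth flowers obtained from~\eqref{eq:Kj}.
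For fixed $i$, the set $\Omega_{1,i}$ lies in a ball $B'$ with $\overline{B'}\subset B$, and $B'\subset\Omega_{2,j}$ for large $j$.
Thus $G_{\Omega_{1,i}}\le G_{\Omega_{2,j}}$ in $\Omega_{1,i}\setminus\{0\}$.
We let $j\to\infty$ and then $i\to\infty$, using Lemma~\ref{lem:approx}.
\end{proof}

\begin{remark}[Explicit bounds]
Balls containing the origin are flowers, so either $\Omega_1$ or $\Omega_2$ may be taken equal to $B$.
Every point of a flower lies in an inscribed ball containing the pole.
Boggio's formula~\cite{Boggio} therefore gives an explicit positive lower bound, and an explicit upper bound, for $G_\Omega$ at every point.
\end{remark}

\begin{remark}[Examples]
Theorem~\ref{thm:green} applies to the union of any two overlapping balls, whatever their radii and however small the overlap, for every pole in their intersection.
It applies in the same way to any bounded union of open balls with a common point.
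The hypothesis cannot be weakened to star-shapedness with respect to the pole, as the ellipses in~\cite{Garabedian} show.
\end{remark}

%-----------------------------------------------------------
\section{Absence of separation}\label{sec:flows}
%-----------------------------------------------------------

\subsection{Axisymmetric Stokes flow}

\begin{thm}[No separation from a convex body of revolution]\label{thm:stokes}
Let $\Bcal\subset\R^3$ be any convex body of revolution, and let $\vbf$ solve~\eqref{eq:stokes}.
\begin{enumerate}[(i)]
\item At every point of the fluid off the axis, $\omega<0$ and $0<\psi<r^2/2$.
At every smooth point of $\partial\Bcal$ off the axis, $\omega<0$.
\item The velocity vanishes nowhere in $\R^3\setminus\Bcal$.
\item For each $t>0$, the level set $\{\psi=t\}$ in the meridian half-plane is a single streamline, running from $z=-\infty$ to $z=+\infty$. In particular, there are no eddies.
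\item Let $\xi$ be a smooth point of $\partial\Bcal$ at distance $r>0$ from the axis.
If $\xi$ lies on the boundary of a ball of radius $R_1$ contained in $\Bcal$, and on the boundary of a ball of radius $R_2$ containing $\Bcal$, then
\begin{equation}\label{eq:wall}
\frac{3r}{2R_2^2}\le|\omega(\xi)|\le\frac{3r}{2R_1^2}.
\end{equation}
Each inequality needs only the corresponding ball, and is an equality when $\Bcal$ is that ball.
\end{enumerate}
\end{thm}
\begin{proof}
Let $K\subset\R^5$ be the body~\eqref{eq:lift}, and let $u$ be its potential.
Smooth points of $\partial\Bcal$ off the axis correspond to smooth points of $\partial K$.
Assertion (i) then follows from Theorem~\ref{thm:potential} and~\eqref{eq:representation}.

\paragraph*{\textbf{Stagnation points.}}
On the axis, $\vbf=u\,\ebf_z\ne0$.
Suppose that $\vbf$ vanishes at a point of the fluid with $r>0$, and let $x=(z,Y)\in E$ be a corresponding point.
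By~\eqref{eq:representation}, $\partial_zu=0$ and $\partial_ru=-2u/r$ there. Consequently,
\[
\Phi(x)=\Big(z,\ \Big(1+\frac{4u}{r^2\Delta u}\Big)Y\Big).
\]
By Theorem~\ref{thm:potential}, this point lies in $K$ and the factor multiplying $Y$ exceeds $1$.
Property~\eqref{eq:solid} gives $x\in K$, a contradiction.

\paragraph*{\textbf{Streamlines.}}
Extend $\psi$ by zero to the body.
In the half-plane $r>0$, it is an $H^2_{\mathrm{loc}}$ function of two variables, and hence continuous.
Since $0\le\psi\le r^2/2$, it is continuous up to the axis.
The set $\{\psi=t\}$ is therefore closed and meets neither the body nor the axis.
By (ii), it is a smooth one-dimensional manifold. Its components are closed curves or curves unbounded in both directions.

A closed component cannot surround the section of the body, which is connected and meets the axis.
It would thus enclose fluid only, and $\psi$ would have an extremum inside it, contrary to (ii).

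At infinity, $u\to1$ and $v_z\to1$ uniformly.
Hence $r$ is bounded on $\{\psi=t\}$. Moreover, for large $|z|$, the function $r\mapsto\psi(z,r)$ increases strictly from $0$ to $\infty$.
The level set thus has exactly two ends, at $z=\pm\infty$, and so consists of one curve.

\paragraph*{\textbf{Bounds on the wall vorticity.}}
After a rotation, $\xi=(z,r,0)$.
The centres of the two balls lie on the normal line at $\xi$, and so in the plane $y_2=0$.
Consider the map
\[
\Pi(z,Y):=\big(z,\ Y_1,\ |(Y_2,Y_3,Y_4)|\big).
\]
We have $K=\Pi^{-1}(\Bcal)$.
The preimages of the two closed balls are closed balls $K_1\subset K\subset K_2$ in $\R^5$, with radii $R_1$ and $R_2$.
They touch $\partial K$ at $\widehat\xi:=(z,r,0,0,0)$.

By Lemma~\ref{lem:infinity}, for each of the two inclusions we may move the origin to the interior of the smaller body.
Theorem~\ref{thm:green}(ii) and~\eqref{eq:potential} then give $u_{K_2}\le u\le u_{K_1}$ on the outer normal ray at $\widehat\xi$.
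The three functions vanish at $\widehat\xi$ with their gradients, and their second normal derivatives there equal their Laplacians.
Using~\eqref{eq:ball}, we deduce that
\[
3R_2^{-2}\le\Delta u(\widehat\xi\,)\le3R_1^{-2}.
\]
Bound~\eqref{eq:wall} follows from~\eqref{eq:representation}.
\end{proof}

\begin{remark}[Lenses, cones and cylinders]
Theorem~\ref{thm:stokes} covers every biconvex or plano-convex lens.
The wall vorticity is strictly negative on both faces away from the axis, however close to the rim.
This rules out the separation suggested in~\cite{MichaelONeill} for thin asymmetric biconvex lenses.
Likewise, no eddy forms on the flat base of a cone, a hemisphere or a finite cylinder.
Convexity cannot be dropped, since spherical caps~\cite{DOR} and thin concave--convex lenses~\cite{MichaelONeill} do cause separation.
\end{remark}

\subsection{Small Reynolds numbers}
We now add the inertial term $\Rey\,(\vbf\cdot\nabla)\vbf$ to the momentum equation in~\eqref{eq:stokes}.
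Leray's construction~\cite[Chapter~X]{Galdi}, carried out among axisymmetric fields without swirl, provides weak solutions $\vbf_\Rey$ such that
\begin{equation}\label{eq:leray}
\vbf_\Rey-\ebf_z\in L^6,\qquad\sup_{0<\Rey\le1}\Vert\nabla\vbf_\Rey\Vert_{L^2}<\infty.
\end{equation}

\begin{cor}[Persistence under weak inertia]\label{cor:NS}
Let $\Bcal$ be a smooth convex body of revolution.
Let $(\vbf_\Rey)$ be any family of steady, axisymmetric Navier--Stokes flows past $\Bcal$, without swirl, satisfying~\eqref{eq:leray}.
For all sufficiently small $\Rey$, the vorticity $\omega_\Rey$ is negative on $\partial\Bcal$ off the axis.
\end{cor}
\begin{proof}
By Sobolev's inequality, $\vbf_\Rey-\ebf_z$ is bounded in $L^6$.
The local $L^q$ estimates for the Stokes system~\cite[Chapter~IV]{Galdi} and the usual bootstrap then bound $\vbf_\Rey$ in $\mathcal C^3$ up to the wall, on bounded subsets of the fluid.
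Every limit point as $\Rey\to0$ is a weak solution of~\eqref{eq:stokes}, and so equals $\vbf$.
Hence $\vbf_\Rey\to\vbf$ in $\mathcal C^2$ up to the wall.

The $y_1$-component of $\curl\vbf_\Rey$ is $-y_2\,\omega_\Rey/r$. On the plane $y_2=0$, its derivative with respect to $y_2$ is $-\omega_\Rey/r$.
Therefore $\omega_\Rey/r\to\omega/r=-\Delta u/2$ uniformly on $\partial\Bcal$ off the axis.
The boundary of the body~\eqref{eq:lift} is smooth also at its poles, because a smooth even function of $r$ is a smooth function of $r^2$.
By Theorem~\ref{thm:potential}(iii), $\Delta u$ has a positive minimum on $\partial K$, and the assertion follows.
\end{proof}

\subsection{Symmetric plane flow}
Let $\Sigma$ be a convex body in the $(z,y)$-plane, symmetric about the $z$-axis, with $0\in\inte\Sigma$.
By the Stokes paradox, the only bounded Stokes flow outside $\Sigma$ which vanishes on $\partial\Sigma$ is zero~\cite{ChangFinn}.
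The flow past $\Sigma$ along the axis is therefore described by the unique biharmonic stream function which is clamped on $\partial\Sigma$ and satisfies $\psi=y\log|x|+O(|x|)$ at infinity.

\begin{cor}[No separation from a symmetric convex cylinder]\label{cor:plane}
Outside $\Sigma$, the functions $\psi$ and $\Delta\psi$ have the sign of $y$, and $\nabla\psi\ne0$.
At smooth points of $\partial\Sigma$ off the axis, $\Delta\psi$ has the sign of $y$ as well.
\end{cor}
\begin{proof}
Let $u$ be the potential of the convex body $\{(z,Y)\in\R\times\R^3:(z,|Y|)\in\Sigma\}\subset\R^4$, and set $\psi(z,y):=y\,u(z,y,0,0)$.
Then $\Delta\psi=y\,\Delta u$ and $\Delta^2\psi=y\,\Delta^2u=0$, where the Laplacians of $u$ are taken in $\R^4$.
Expansion~\eqref{eq:expansion} gives the required growth.
The clamped conditions follow as in~\eqref{eq:hardy}, now with Hardy's inequality in $\R^3$.
Thus $\psi$ is the stream function, and the signs follow from Theorem~\ref{thm:potential}.

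On the axis, $\partial_y\psi=u>0$.
Off the axis, $\nabla\psi=0$ would give $\partial_zu=0$ and $\partial_ru=-u/r<0$, with $r=|y|$.
This contradicts Theorem~\ref{thm:potential}(i) exactly as in the proof of Theorem~\ref{thm:stokes}(ii).
\end{proof}

%-----------------------------------------------------------
\section{Conclusions}\label{sec:conclusions}
%-----------------------------------------------------------

We have shown that axial Stokes flow can separate from a body of revolution only if the body is not convex.
On convex bodies, the streamlines have the same topology as those past a sphere, and the wall vorticity is bounded sharply in terms of touching balls.
The underlying result is the positivity of the clamped Green function on every bounded union of balls containing the pole, in all dimensions and with no smoothness assumption.

Several questions remain open.
We do not know whether plane flow past an arbitrary convex cylinder, at arbitrary incidence, has exactly two changes of sign of the wall vorticity.
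The argument also does not extend directly to the Brinkman or Oseen equations, or to $(-\Delta)^m$ with $m\ge3$, because the functions~\eqref{eq:companion} are then no longer harmonic.

\end{document}
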